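\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide,enumerate}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\la}{\lambda}
\newcommand{\SL}{\mathrm{SL}(2,\mathbb C)}
\newcommand{\tsimp}{T_{\mathrm{simple}}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ext}{Ext}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}

\title[Lyapunov exponents of measured laminations]{Lyapunov exponents of measured laminations and equidistribution for simple closed geodesics}
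\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for almost every representation of a surface group into $\SL$, discrete or not, the translation length of simple closed curves extends to a H\"older continuous function on the space of measured laminations. The extension is given by a Lyapunov exponent, whose $dd^c$ attaches to each lamination $\la$ a positive closed current $T_\la$ on the character variety. For \emph{every} sequence of long closed geodesics converging to $\la$, the hypersurfaces where these geodesics become parabolic equidistribute towards $T_\la$. This answers a question of Deroin and Dujardin on simple closed geodesics. We also show, in every genus, that the iterates of any principal divisor under a pseudo-Anosov mapping class equidistribute.
\end{abstract}

\maketitle

\section*{Introduction}

Let $S$ be an oriented surface of genus $g$ with $n$ punctures, where $d=3g-3+n\geq 1$, and put $G=\pi_1(S)$. Fix a complete hyperbolic structure $X$ of finite area on $S$, with length function $\ell$. Our parameter space is the character variety $\cX$ of irreducible representations of $G$ into $\SL$. If there are punctures, we require peripheral loops to be parabolic of trace $-2$, and we keep the connected component containing the Fuchsian representations. Thus $\cX$ is a connected complex manifold of dimension $2d$. A closed geodesic $\gamma$ and a number $t\in\cc$ define a divisor
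$$Z(\gamma,t)=\set{\rho\in \cX,\ \tr^2\rho(\gamma)=t}.$$

Building on their work \cite{DD1}, Deroin and Dujardin proved in \cite{DD2} that for a \emph{random} long closed geodesic, $\frac1{2\ell(\gamma)}[Z(\gamma,t)]$ is close to a bifurcation current, the $dd^c$ of the Lyapunov exponent of Brownian motion. They asked what happens for \emph{simple} closed geodesics \cite[\S 4.4]{DD2}. These are the curves which produce the cusps on the boundary of quasi-Fuchsian space, and which govern the action of the mapping class group $\Mod(S)$. Their number grows only polynomially, and the theory of random matrix products does not apply to them.

\medskip

Limits of simple geodesics form the space $\ML$ of compactly supported measured laminations. We view a closed geodesic or a lamination $\la$ as a measure of mass $\ell(\la)$ on $T^1X$, invariant under the geodesic flow and under reversal of direction. It then has a Lyapunov exponent $\chi_\la(\rho)$, which is plurisubharmonic (psh) in $\rho$. For a closed geodesic, $2\chi_\gamma(\rho)$ is the translation length of $\rho(\gamma)$ in $\hh^3$.

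In general a Lyapunov exponent is only upper semicontinuous with respect to the invariant measure. For discrete and faithful $\rho$, it is a theorem of Thurston and Brock \cite{Br}, based on the geometry of the quotient $3$-manifold, that length extends continuously to $\ML$. Our first result says that, generically, discreteness is not needed.

\begin{theo}\label{theo:length}
There is a set $E\subset\cX$ of Hausdorff dimension at most $\dim_\rr\cX-2$ such that for every $\rho\notin E$, the function $\la\mapsto\chi_\la(\rho)$ is continuous on $\ML$. In Dehn--Thurston coordinates it is locally H\"older continuous of every exponent less than $1/2$. Moreover, almost every real character lies outside $E$.
\end{theo}

The bound on the dimension is sharp for every closed surface (see \S\ref{subs:sharp}). No assumption is made on the laminations: they may have closed leaves, or fail to be uniquely ergodic. The closest earlier results go in a different direction. Damanik and Lenz \cite{DL} obtain uniform convergence to the exponent for all locally constant cocycles, over a base satisfying Boshernitzan's condition. Ghazouani and Martin-Baillon \cite{GMB} describe the zero set of $\la\mapsto\chi_\la(\rho)$ for real representations of the once-punctured torus. They conjecture a similar picture for generic representations of closed surfaces, and Theorem \ref{theo:length} gives the closedness of this zero set almost everywhere.

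\medskip

Put $T_\la=dd^c\chi_\la$. The second result is a deterministic equidistribution theorem.

\begin{theo}\label{theo:equidist}
The map $\la\mapsto T_\la$ is continuous and injective on $\ML$. Let $(\gamma_k)$ be any sequence of closed geodesics such that $\ell(\gamma_k)\to\infty$ and $\gamma_k/\ell(\gamma_k)$ converges to a lamination $\la$ of length $1$. Then for every $t\in\cc$,
$$\frac{1}{2\ell(\gamma_k)}[Z(\gamma_k,t)]\underset{k\to\infty}\longrightarrow T_\la .$$
\end{theo}

In particular, for distinct simple geodesics, the normalized divisors converge if and only if the geodesics converge in Thurston's sphere $\ML^1=\set{\ell=1}$, and the possible limits form a copy of that sphere. The $\gamma_k$ need not be simple, though. On a closed surface the theorem applies, after extraction, as soon as $\gamma_k$ has $o(\ell(\gamma_k)^2)$ self-intersections \cite{Bo}. For unrestricted geodesics the limit can depend on $t$ (see \S\ref{subs:shimizu}).

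Combining this with Mirzakhani's counting theorem \cite{Mir} gives the counterpart of the main results of \cite{DD2}. Let $m_X$ be the probability measure on $\ML^1$ induced by the Thurston measure of cones in $\set{\ell\leq1}$.

\begin{theo}\label{theo:random}
Fix $t\in\cc$ and a topological type of simple closed geodesic. Choose $\gamma$ uniformly among the geodesics of this type of length at most $r$. As $r\to\infty$, the current $\frac1{2\ell(\gamma)}[Z(\gamma,t)]$ converges in law to $T_\la$, where $\la$ has law $m_X$. Its expectation converges to $\tsimp=\int T_\la\, dm_X(\la)$. The support of $\tsimp$ is the closure of the set of representations for which some simple closed geodesic is not loxodromic.
\end{theo}

So, in contrast with \cite{DD2}, the limit remains random.

\medskip

The method applies to any regular function $f\not\equiv 0$ on $\cX$, that is, any polynomial in the traces. By the trace identities we can write $f=\sum_{m\in\Sigma}c_m\tr_m$ with $c_m\neq0$, where $\Sigma$ is a finite set of multicurves and $\tr_m$ is the product of the traces of the components of $m$, with multiplicity. For $\phi\in\Mod(S)$, let $\norm{\phi}$ be the maximum of $\ell(\phi^{\pm1}\la)$ over $\la\in\ML^1$.

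\begin{theo}\label{theo:hyp}
For every such $f$ and every compact set $K\subset\cX$, there is $C$ such that
$$\Big\Vert\log\abs{f\circ\phi^{-1}}-\max_{m\in\Sigma}\chi_{\phi m}\Big\Vert_{L^1(K)}\leq C\log(2\norm{\phi})\quad\text{for all }\phi\in\Mod(S).$$
In particular, let $\phi$ be pseudo-Anosov, with dilatation $\Lambda$ and attracting and repelling laminations $\la^\pm$, normalized by $i(\la^+,\la^-)=1$. Then
$$\Lambda^{-k}(\phi^k)_*[f=0]\underset{k\to\infty}\longrightarrow \Big(\max_{m\in\Sigma}i(m,\la^-)\Big)\,T_{\la^+}.$$
\end{theo}

When $d=1$, the variety $\cX$ is a cubic surface. In that case Cantat \cite{Ca} constructed Green currents for pseudo-Anosov classes by analogy with H\'enon maps; see Girand \cite{Gi} for their relation with Lyapunov exponents.

\medskip

Here is the main idea. Given a pants decomposition $P$, replace the exponential Fenchel--Nielsen coordinates of $\rho$ by their absolute values. This defines a hyperbolic surface $Y_P(\rho)$, the \emph{shadow} of $\rho$. Similar unbending operations, going back to Thurston's pleated surfaces, are known to give upper bounds for lengths (see e.g. \cite{GS}). What we need is a lower bound, uniform in $P$. In suitable coordinates, the trace of a simple curve $\gamma$ is a rational function of degree about $i(P,\gamma)$, so its size rarely depends much on the arguments of the coordinates. The meaning of ``rarely'' is the same for all $P$ up to a polynomial factor, because the symplectic volume is invariant under $\Mod(S)$ and has polynomial growth. Finally, a curve of length $N$ admits a pants decomposition for which $\ell(P)$ and $i(P,\gamma)$ are both $O(\sqrt N)$. This explains the exponent $1/2$.

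\medskip

Section \ref{sec:prel} collects what we need about laminations, coordinates and psh functions. Shadows are studied in \S\ref{sec:lyap}, which ends with the proof of Theorem \ref{theo:length}. The other theorems are proved in \S\ref{sec:equidist}. In \S\ref{sec:further} we discuss sharpness and what remains open.

\section{Preliminaries}\label{sec:prel}

The letters $C,c$ and the symbols $\lesssim$, $\asymp$, $O(\cdot)$ refer to positive constants which may depend on $X$ and on the data fixed in the statement at hand, such as a compact set $K\subset\cX$. We normalize $dd^c$ so that $dd^c\log\abs f=[f=0]$. From now on, a \emph{curve} is a simple closed geodesic, and a \emph{multicurve} is a possibly empty sum of disjoint curves with positive integer weights.

\subsection{Measured laminations}\label{subs:ml}
General references are \cite{FLP,PH}. All laminations in $\ML$ lie in one compact part of $X$, so a curve $\gamma$ is represented in $G$ by a word of length $O(\ell(\gamma))$. A finite set of curves $\Delta$ \emph{fills} if $i(\Delta,\la)>0$ for all $\la\neq0$; here and below, $i$ and $\ell$ are summed over $\Delta$. We fix such a set. By compactness and homogeneity,
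\begin{equation}\label{eq:basic}
i(\la,\mu)\lesssim\ell(\la)\ell(\mu),\qquad i(\Delta,\la)\asymp\ell(\la).
\end{equation}

A pants decomposition $(a_1,\dots,a_d)$ gives homogeneous Dehn--Thurston coordinates $(p_i,\theta_i)$, which identify $\ML$ with $(\rr^2/\pm1)^d$. We have $p_i=i(a_i,\cdot)$ and $\ell\asymp\sum(p_i+\abs{\theta_i})$. The Dehn twist about $a_i$ adds to $\theta_i$ a fixed nonzero multiple of $p_i$. When $p_i=0$, the number $\abs{\theta_i}$ is proportional to the weight of the leaf $a_i$. Multicurves have integer coordinates, and every lamination is at bounded distance from a multicurve. The intersection number with a given curve is piecewise linear, with finitely many pieces.

Let $\abs{\la-\la'}$ be the distance in one fixed system of such coordinates. By a theorem of Rees \cite{Re} and Luo--Stong \cite{LS},
\begin{equation}\label{eq:lip}
\abs{i(\nu,\la)-i(\nu,\la')}\lesssim\ell(\nu)\abs{\la-\la'}\qquad(\nu,\la,\la'\in\ML).
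\end{equation}

\begin{lem}\label{lem:lip}
Uniformly for $Y$ in Teichm\"uller space, $\abs{\ell_Y(\la)-\ell_Y(\la')}\lesssim\ell_Y(\Delta)\abs{\la-\la'}$.
\end{lem}

\begin{proof}
By density and homogeneity we may assume that $\la,\la'$ are multicurves, with $\ell_Y(\la)\geq\ell_Y(\la')$. Complete $\la$ to a maximal geodesic lamination, and let $\nu\in\ML$ be the class of its horocyclic foliation in $Y$. Then $i(\nu,\cdot)\leq\ell_Y$, with equality at $\la$ (see \cite[\S 9]{Th}, \cite{Pa}). Hence $\ell(\nu)\lesssim i(\nu,\Delta)\leq\ell_Y(\Delta)$ and $\ell_Y(\la)-\ell_Y(\la')\leq i(\nu,\la)-i(\nu,\la')$. Now apply \eqref{eq:lip}.
\end{proof}

\begin{lem}\label{lem:balanced}
If $N\geq1$ and $\ell(\la)\leq N$, there is a pants decomposition $P$ such that
$$\ell(P)+i(P,\la)\lesssim\sqrt N.$$
\end{lem}

\begin{proof}
Extremal length satisfies $\Ext_X\asymp\ell^2$ on $\ML$. The Teichm\"uller ray from $X$ directed by $\la$ (see \cite{HM}) contains a surface $X'$ which is $N$-quasiconformal to $X$ and satisfies $\Ext_{X'}(\la)=N^{-1}\Ext_X(\la)\lesssim N$. By Bers' theorem and Maskit's comparison of lengths \cite{Ma}, there is a pants decomposition whose curves $a$ satisfy $\Ext_{X'}(a)\lesssim1$. Then $\ell(a)^2\lesssim\Ext_X(a)\lesssim N$. Minsky's inequality \cite{Min} gives $i(a,\la)^2\leq\Ext_{X'}(a)\Ext_{X'}(\la)\lesssim N$.
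\end{proof}

\begin{lem}\label{lem:models}
There is a finite set of pants decompositions, called \emph{models}, such that:
\begin{enumerate}[(i)]
\item every pants decomposition can be written $P=\phi P_0$, with $P_0$ a model and $\norm\phi\lesssim\ell(P)$;
\item if no curve of the model $P_0$ is a leaf of $\mu\in\ML$, there is a multitwist $\tau$ about $P_0$ with $\ell(\tau\mu)\lesssim i(P_0,\mu)$. If $\mu$ is a curve, we can also ensure that $\norm\tau\lesssim\ell(\mu)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P=(a_i)$. Call $b_i$ \emph{dual} to $a_i$ if it is disjoint from the other $a_j$ and crosses $a_i$ the least possible positive number of times. A dual curve can be built from one or two orthogeodesics of the pants adjacent to $a_i$, together with subarcs of $a_i$. Since $\ell(a_i)$ is at least the systole of $X$, the hexagon formulas bound these orthogeodesics by $C\ell(P)$. So $P$ is contained in a filling system $M=(a_i,b_i)$ with $\ell(M)\lesssim\ell(P)$.

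The curves dual to $a_i$ form at most two orbits under the twist about $a_i$. Hence such systems form finitely many $\Mod(S)$-orbits. Choose a representative $M_0$ of each; their pants decompositions are the models. If $M=\phi M_0$, then \eqref{eq:basic} gives $\ell(\phi^{-1}\la)\asymp i(M,\la)\lesssim\ell(P)\ell(\la)$. Therefore also $\ell(\phi\la)\asymp i(\phi^{-1}M_0,\la)\lesssim\ell(P)\ell(\la)$. This proves (i).

For (ii), use the Dehn--Thurston coordinates of $P_0$. If $p_i=0$, then $\theta_i=0$. Otherwise a power $k_i$ of the twist achieves $\abs{\theta_i}\lesssim p_i$, and $\abs{k_i}\lesssim\ell(\mu)$ when $p_i$ is an integer. Finally $\norm\tau\lesssim1+\max\abs{k_i}$.
\end{proof}

\subsection{Coordinates on the character variety}\label{subs:chart}
The classes of irreducible representations whose peripheral elements are parabolic of trace $-2$ form a complex manifold of dimension $2d$. It carries a holomorphic symplectic form $\omega$, which is invariant under $\Mod(S)$ and restricts to a multiple of the Weil--Petersson form on the Fuchsian locus \cite{Go1,GHJW}. Let $\vol$ be the associated smooth measure. We write the action so that $\tr(\phi\rho)(\phi\gamma)=\tr\rho(\gamma)$.

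We use a rational version of the Fenchel--Nielsen coordinates (compare \cite{Ka}). Points of $(\cc^*)^{2d}$ are written $x=(u,v)$, with $u,v\in(\cc^*)^d$.

\begin{lem}\label{lem:chart}
Given a pants decomposition $(a_i)$, there are a nonzero polynomial $q(u)$ and representations $\rho_x$, defined when $q(u)\neq0$, with the following properties.
\begin{enumerate}[(i)]
\item The matrix entries belong to $\qq[u,q(u)^{-1},v^{\pm1}]$, and $\tr\rho_x(a_i)=-u_i-u_i^{-1}$.
\item If $u_i>1$ and $v_i>0$ for all $i$, then $\rho_x$ defines a point of Teichm\"uller space, with twist parameters $\pm2\log v_i+h_i(u)$ for some functions $h_i$.
\item If $\tr\rho(a_i)=-u_i-u_i^{-1}$ for all $i$ and $q(u)\neq0$, then $\rho$ is conjugate to some $\rho_{(u,v)}$, and the $v_i$ are unique up to sign.
\item The Dehn twist about $a_i$ multiplies $v_i$ by $-u_i^{\pm1}$.
\item The pull-back of $\vol$ is a Haar measure on $(\cc^*)^{2d}$.
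\end{enumerate}
\end{lem}

\begin{proof}
Label the three ends of each pair of pants by $a,b,c$, where the label is $u_i$ along $a_i$ and $1$ at a puncture. Equip it with the flat bundle whose holonomy is generated by
$$\begin{pmatrix}-a&1\\0&-a^{-1}\end{pmatrix},\qquad\begin{pmatrix}-b&0\\w&-b^{-1}\end{pmatrix},\qquad w=-c-c^{-1}-ab-(ab)^{-1}.$$
The boundary traces are $-a-a^{-1}$, $-b-b^{-1}$, $-c-c^{-1}$. For $a,b,c\geq1$ this is the holonomy of a hyperbolic pair of pants \cite{Go2}. By connectedness its orientation is constant, and we make it agree with that of $S$ by conjugating by $\mathrm{diag}(1,-1)$ if necessary.

Orient $a_i$. On each of its sides, choose a frame of determinant $1$, defined over $\qq(u)$, in which its holonomy is $-\mathrm{diag}(u_i,u_i^{-1})$. Glue the two frames by $\mathrm{diag}(v_i,v_i^{-1})$. Let $q$ vanish at all the poles, at $u_i=\pm1$, and wherever a pair of pants has reducible holonomy. Then (i) and (iv) are clear. In the situation of (ii), we are gluing positively oriented hyperbolic pants by orientation preserving isometries, and $v_i$ acts by translation along $a_i$; this gives (ii).

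An irreducible representation of a pair of pants is determined by its boundary traces, and has only $\pm1$ as automorphisms. Since gluing maps commute with the holonomy of $a_i$, they are diagonal. This gives (iii). By (ii) and Wolpert's formula \cite{Wo}, the pull-back of $\omega^d$ is a constant multiple of $\bigwedge dx_j/x_j$ on an open subset of $\rr^{2d}$. By analytic continuation this holds everywhere, whence (v).
\end{proof}

By (iii), the connected image of this chart meets every component of the Fuchsian locus. So $\cX$ is well defined and invariant under $\Mod(S)$.

Write $\abs x=(\abs{x_j})_j$ and $y=(\log\abs{x_j})_j\in\rr^{2d}$, and let $\cC=\set{y,\ y_1,\dots,y_d>0}$. The map $(\tr\rho(a_i))_i$ is generically a submersion on $\cX$. Hence almost every $\rho\in\cX$ equals $\rho_x$ for some $x=x(\rho)$ with $y\in\cC$ and $q(\abs u)\neq0$, and $\abs x$ is uniquely determined. We define the \emph{shadow} $\sigma(\rho)$ as the point of Teichm\"uller space given by $\rho_{\abs x}$. By (iv),
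\begin{equation}\label{eq:commute}
\sigma(\tau\rho)=\tau\sigma(\rho)\quad\text{for every multitwist $\tau$ about $(a_i)$.}
\end{equation}
We also fix a power $Q(x)$ of $q(u)\prod x_j$ such that $Q(x)\rho_x(g)$ has polynomial entries for all $g$ in a finite symmetric generating set of $G$.

\subsection{Exponential estimates}
Let $\Omega\subset\cc^D$ be a domain, $\Omega'\Subset\Omega$ and $A>0$. The psh functions $W\leq A$ on $\Omega$ with $\sup_{\Omega'}W\geq-A$ form a relatively compact family in $L^1_{\rm loc}$. By a theorem of Dinh, Nguyen and Sibony \cite{DNS}, if $\nu=(dd^cW_0)^D$ with $W_0$ psh and H\"older continuous, then uniformly in this family
\begin{equation}\label{eq:dns}
\nu\big(\Omega'\cap\set{W<-s}\big)\leq Ce^{-cs}\qquad(s\geq0).
\end{equation}
Taking $W_0=\sum\log^+\abs{x_j}$ or $W_0=\sum\abs{\Im x_j}$, we see that this applies to the Haar measure of the unit torus and to the Lebesgue measure of $\rr^D$.

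For $y\in\rr^D$, let $\TT_y=\set{\abs{x_j}=e^{y_j}}$, with its Haar probability measure, and put $W^\sharp(y)=\max_{\TT_y}W$. A psh function $W\not\equiv-\infty$ on $\cc^D$ has \emph{degree at most} $N>0$ if $W\leq N\log^+\norm x+O(1)$. Here $\norm\cdot$ is the sup norm. By convexity, $W^\sharp$ is then $N$-Lipschitz. The following is a form of the Cartan--Remez inequality.

\begin{lem}\label{lem:remez}
There are $C,c$ depending only on $D$ such that, for $W$ of degree at most $N$ and $s\geq0$, the following sets have measure at most $Ce^{-cs}$:
\begin{enumerate}[(i)]
\item the set of $x\in\TT_y$ with $W(x)<W^\sharp(y)-Ns$, for any given $y$;
\item the set of $y$ in any given unit cube with $W(e^y)<W^\sharp(y)-Ns$.
\end{enumerate}
\end{lem}

\begin{proof}
After dilating the coordinates, we may assume that $y=0$ in (i) and that the cube is $[0,1]^D$ in (ii). Normalize $W$ so that $N=1$ and $W^\sharp(0)=0$. Then $W\leq\log^+\norm x$, and $0\leq W^\sharp\leq1$ on the cube. Both claims follow from \eqref{eq:dns}.
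\end{proof}

\section{The Lyapunov exponent associated to a measured lamination}\label{sec:lyap}

\subsection{Definition}\label{subs:def}
For $\rho\in\cX$ there is an equivariant Lipschitz map $F:\widetilde X\to\hh^3$, with locally uniform Lipschitz constant \cite[proof of Prop. 2.2]{DD2}. For $\xi\in T^1X$, let $\delta_r(\xi)$ be the distance between the images under $F$ of the ends of a lift of the geodesic segment of length $r$ issued from $\xi$. This is a subadditive cocycle of bounded continuous functions. For a finite flow-invariant measure $\mu$ we put
$$\chi_\mu(\rho)=\lim_{r\to\infty}\frac1{2r}\int\delta_r\,d\mu=\inf_{r>0}\frac1{2r}\int\delta_r\,d\mu.$$
This is additive in $\mu$, and upper semicontinuous on probability measures. On a compact subset of $\cX$ it lies between $0$ and $C$ times the mass of $\mu$. For a closed geodesic, $\chi_\gamma(\rho)$ is the logarithm of the spectral radius of $\rho(\gamma)$, so
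\begin{equation}\label{eq:trace}
\big|\chi_\gamma(\rho)-\log^+\abs{\tr\rho(\gamma)}\big|\leq\log2.
\end{equation}

If $\rho$ is the holonomy of a hyperbolic structure $Y$, we can take $F$ bi-Lipschitz onto a plane. By the Morse lemma, $\delta_r$ is then additive up to a constant. Hence $\chi_\mu(Y)$ is continuous on probability measures, and $\chi_\la(Y)=\ell_Y(\la)/2$.

On the support of $\la\in\ML$ we have $\delta_r(\xi)=2\log\norm{\rho(g)}+O(1)$, locally uniformly in $\rho$, where $g=g(\xi,r)\in G$ has word length $O(r+1)$. Taking $r=2^k$, we see that $\chi_\la$ is locally a decreasing limit of psh functions, so it is psh. We also get
\begin{equation}\label{eq:growth}
\chi_\la(\rho)\leq C\ell(\la)\max_g\log\norm{\rho(g)},
\end{equation}
where $g$ runs over the generators and $C$ does not depend on $\rho$.

A lamination is \emph{ergodic} if its transverse measure is. Every lamination is a finite sum of ergodic ones. The next lemma is a closing argument of the usual kind, arranged so as to produce simple curves.

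\begin{lem}\label{lem:closing}
Let $\rho\in\cX$ and let $\la\in\ML^1$ be ergodic. There are curves $\gamma_k$ such that $\gamma_k/\ell(\gamma_k)\to\la$ and $\chi_{\gamma_k}(\rho)/\ell(\gamma_k)\to\chi_\la(\rho)$.
\end{lem}

\begin{proof}
This is trivial if $\la$ is a closed leaf. If $\chi:=\chi_\la(\rho)=0$, it follows from upper semicontinuity and the density of weighted curves. So assume that $\chi>0$ and that there is no closed leaf.

Fix a short geodesic arc $J_0$ crossing $\la$, and a lift of it to $\widetilde X$. Label its sides $\pm$, and let $c_z^\pm(r)$ be the two half-leaves issued from $z\in J_0$. By the theorems of Birkhoff and Oseledets, the following holds for almost every $z$. Both half-leaves, with their orientation forgotten, equidistribute towards $\la$. Moreover $d(F(z),F(c_z^\pm(r)))\sim2\chi r$, and the $F(c^\pm_z(r))$ converge to two distinct points of $\partial\hh^3$. By Egorov's theorem, there is a set $R\subset J_0$ of positive transverse measure on which these convergences are uniform, and on which the two limit points lie in fixed disjoint closed discs $D^\pm$. Let $J$ be a small interval centered at a density point $z_0$ of $R$, so that $\la(J\setminus R)<\la(J)/4$.

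The interval $J$ cuts the leaves into arcs. Call an arc \emph{mixed} if its ends arrive on opposite sides of $J$, and \emph{regular} if both ends are in $R$. Mixed arcs occupy the same measure on the two sides of $J$, while irregular arcs occupy less than half of each side. So either there is a regular mixed arc, or each side carries a regular arc with both ends on that side. In the first case, close the arc along $J$. In the second, join the ends of one arc to the ends of the other by two disjoint paths in a thin neighborhood of $J$.

In both cases we obtain a simple loop $\gamma$, made of one or two regular arcs, which passes from one side of $J$ to the other at each junction. As $J$ shrinks, these arcs become long, since there is no closed leaf, and the jumps at the junctions tend to $0$ in $T^1X$. By the Anosov closing lemma, $\ell(\gamma)$ is equivalent to the total length of the arcs, and $\gamma/\ell(\gamma)\to\la$.

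A lift of $\gamma$ crosses successive translates $g_jJ$. Consider the broken geodesic in $\hh^3$ with vertices $F(g_jz_0)$. The length of each side is equivalent to $2\chi$ times that of the corresponding arc. After we apply $\rho(g_j)^{-1}$, the $j$th vertex is $F(z_0)$, one of its neighbors is close to $D^+$, and the other is close to $D^-$. So the angles are bounded below while the sides become long. It follows that the translation length of $\rho(\gamma)$ is the length of one period of the broken geodesic, up to $O(1)$. This is equivalent to $2\chi\ell(\gamma)$.
\end{proof}

\subsection{Polynomial volume growth}
In this paragraph we work in the chart of a model $(a_i)$, with fixed dual curves $b_i$. For $L\geq1$ put
$$\cX(L)=\set{\rho\in\cX,\ \chi_{a_i}(\rho)\leq L\text{ and }\chi_{b_i}(\rho)\leq L\text{ for all }i}.$$
Since $\chi_\gamma(\psi\rho)=\chi_{\psi^{-1}\gamma}(\rho)$ for every curve $\gamma$, any compact set $K$ satisfies
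\begin{equation}\label{eq:size}
\psi K\subset\cX(C\norm\psi)\quad\text{for all }\psi\in\Mod(S).
\end{equation}
Normalize the Haar measure of $(\cc^*)^{2d}$ so that it has mass $1$ over each unit cube in the variable $y$. For a Borel set $B$, let $\langle B\rangle$ be the supremum of the measures of the parts of $B$ lying over unit cubes.

\begin{lem}\label{lem:volume}
We have $\vol\set{\rho\in\cX(L),\ x(\rho)\in B}\leq CL^{2d}\langle B\rangle^c$.
\end{lem}

\begin{proof}
The trace of $b_i$ depends only on $u$ and $v_i$, so we can write it as $f_i(u,v_i)/(q(u)v_i)^k$ with $f_i$ a polynomial. The hyperbolic length of $b_i$ tends to infinity when one twists about $a_i$ in either direction. Hence $f_i$ contains a monomial of degree greater than $k$ in $v_i$, and one of degree less than $k$. By Cauchy's inequalities, for $y\in\cC$,
$$(\log\abs{f_i})^\sharp(y)\geq ky_{d+i}+\abs{y_{d+i}}-C.$$
On the other hand, if $y\in\cC$ and $\rho_x\in\cX(L)$, then $y_1,\dots,y_d\leq L$ and $\log\abs{f_i(x)}\leq ky_{d+i}+CL$.

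Thus there is $C_1$ such that, when $\norm y\geq C_1L$, the condition $\rho_x\in\cX(L)$ forces $\log\abs{f_i(x)}<(\log\abs{f_i})^\sharp(y)-\norm y/2$ for some $i$. By Lemma \ref{lem:remez}(i), these $x$ have measure at most $Ce^{-c\norm y}$ in $\TT_y$.

Suppose that $\langle B\rangle\leq e^{-s}$, with $s\geq0$. By Lemma \ref{lem:chart}(v), the region $\norm y\geq C_1L+s$ contributes at most $Ce^{-cs}$ to the volume. The rest is covered by $C(L+s)^{2d}$ unit cubes, each contributing at most $Ce^{-s}$.
\end{proof}

\subsection{Comparison with the shadow}
For each pants decomposition, fix a presentation $P=\phi P_0$ as in Lemma \ref{lem:models}(i). Put $Y_P(\rho)=\phi\,\sigma(\phi^{-1}\rho)$, where $\sigma$ is the shadow map of $P_0$. The following is our main estimate.

\begin{prop}\label{prop:shadow}
Let $K\subset\cX$ be compact. For $L\geq1$, $s\geq0$, every pants decomposition $P$ and every multicurve $m$ with $\ell(P),\ell(m)\leq L$,
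$$\vol\set{\rho\in K,\ \abs{\chi_m(\rho)-\chi_m(Y_P(\rho))}>s\,i(P,m)}\leq CL^{6d}e^{-cs}.$$
\end{prop}

\begin{proof}
A multicurve has at most $d$ distinct components, so it suffices to treat a curve $\gamma$. If $\gamma\in P$, the two exponents are equal by construction. Otherwise $N=i(P,\gamma)\geq1$. Apply Lemma \ref{lem:models}(ii) to $\phi^{-1}\gamma$, which has length $O(L^2)$, and put $\psi=\tau\phi^{-1}$. Then $\ell(\psi\gamma)\lesssim N$ and $\norm\psi\lesssim L^3$. With $x=x(\psi\rho)$, equation \eqref{eq:commute} gives
$$\chi_\gamma(\rho)=\chi_{\psi\gamma}(\rho_x),\qquad\chi_\gamma(Y_P(\rho))=\chi_{\psi\gamma}(\rho_{\abs x}).$$

Since $\psi\gamma$ has word length $O(N)$, its trace is of the form $f/Q^k$, where $f$ and $Q^k$ are nonzero polynomials of degree $O(N)$. Apply both parts of Lemma \ref{lem:remez} to $\log\abs f$ and to $\log\abs{Q^k}$. Together with \eqref{eq:trace}, this shows that
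$$B=\set{x,\ \abs{\chi_{\psi\gamma}(\rho_x)-\chi_{\psi\gamma}(\rho_{\abs x})}>Ns}$$
satisfies $\langle B\rangle\leq Ce^{-cs}$. Since $\psi$ preserves volume and maps $K$ into $\cX(CL^3)$, Lemma \ref{lem:volume} concludes the proof.
\end{proof}

Let $A$ be such that every lamination is within distance $A$ of a multicurve. A triple of multicurves $(m_1,m_2,m_3)$ is \emph{$N$-admissible} if there are transverse measures $\la_1,\la_2$ and $\la_3=\la_1+\la_2$ on one geodesic lamination, with $\ell(\la_3)\leq N$ and $\abs{m_j-\la_j}\leq2A+1$. Its \emph{defect} is the function $\chi_{m_3}-\chi_{m_1}-\chi_{m_2}$. The case where $\la_2=0$ and $m_2=\emptyset$ compares two neighboring multicurves.

\begin{prop}\label{prop:defect}
Let $K\subset\cX$ be compact and $N,s\geq1$. The defect $w$ of an $N$-admissible triple satisfies
$$\vol\big\{\rho\in K,\ \abs{w(\rho)}>s\sqrt N\big\}\leq CN^{6d}e^{-cs}.$$
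\end{prop}

\begin{proof}
Let $P$ be given by Lemma \ref{lem:balanced} for $\la_3$. Then $i(P,\la_j)\lesssim\sqrt N$ for each $j$. By \eqref{eq:lip} and \eqref{eq:basic}, also $i(P,m_j)\lesssim\sqrt N$ and $i(P,\Delta)\lesssim\sqrt N$. Apply Proposition \ref{prop:shadow} to the $m_j$ and to the curves of $\Delta$, whose exponents are bounded on $K$. Outside a set of volume $CN^{6d}e^{-cs}$, the surface $Y=Y_P(\rho)$ satisfies
$$\chi_{m_j}(\rho)=\tfrac12\ell_Y(m_j)+O(s\sqrt N),\qquad\ell_Y(\Delta)\lesssim s\sqrt N.$$
By Lemma \ref{lem:lip}, $\ell_Y(m_j)=\ell_Y(\la_j)+O(s\sqrt N)$. Since $\ell_Y(\la_3)=\ell_Y(\la_1)+\ell_Y(\la_2)$, we get $\abs{w(\rho)}\lesssim s\sqrt N$. Rescaling $s$ gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{theo:length}}
Call $\rho$ \emph{good} if there is $C(\rho)$ such that, for all $k\geq1$, the defect of every $2^k$-admissible triple satisfies $\abs{w(\rho)}\leq C(\rho)k^22^{k/2}$. Let $E$ be the Borel set of representations which are not good.

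\subsubsection{Continuity at a good representation}
Fix a good $\rho$; constants may now depend on it. For $\ell(\la)\leq1$, choose multicurves $m_k$ with $\abs{m_k-2^k\la}\leq A$. The triple $(2m_k,\emptyset,m_{k+1})$ is $2^{k+1}$-admissible, and $\chi_{2m_k}=2\chi_{m_k}$. Hence $2^{-k}\chi_{m_k}(\rho)$ converges to a limit $\widehat\chi(\la)$, with an error $O(k^22^{-k/2})$.

If $\ell(\la')\leq 1$ and $\abs{\la-\la'}\leq2^{-k}$, and $m'_k$ is chosen likewise for $\la'$, then $(m_k,\emptyset,m'_k)$ is $2^k$-admissible. So $\widehat\chi$ does not depend on the choices, and
$$\abs{\widehat\chi(\la)-\widehat\chi(\la')}\lesssim k^22^{-k/2}.$$
This is the required modulus of continuity. It remains to identify $\widehat\chi(\la)$ with $\chi_\la(\rho)$.

If $\la$ is a dyadic multiple of a curve, we can take $m_k=2^k\la$ for large $k$, and the two numbers agree. By continuity they agree on all multiples of curves, and by Lemma \ref{lem:closing} they agree on ergodic laminations. Finally, the bound on general admissible triples shows that $\widehat\chi$ is additive on the transverse measures of a geodesic lamination. So is $\la\mapsto\chi_\la(\rho)$, and the two functions coincide.

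\subsubsection{The size of $E$}
We work in a coordinate ball of $\cc^{2d}$. Let $\nu$ be a measure on a smaller ball, of one of two kinds:
\begin{enumerate}[(a)]
\item a measure giving mass at most $r^{4d-2+\alpha}$ to every ball of radius $r$, for some $\alpha>0$;
\item the Lebesgue measure of $\rr^{2d}$, in which case we put $\alpha=1$.
\end{enumerate}
It suffices to show that $\nu(E)=0$. Indeed, case (a) gives the dimension bound by Frostman's lemma. Case (b) deals with real characters, which form the fixed locus of an antiholomorphic involution.

For a function $W$, let $W_r$ be its mean over balls of radius $r$ in case (a), and over polydiscs of radius $r$ in case (b). We claim that if $W$ is psh and $0\leq W\leq1$, then
\begin{equation}\label{eq:means}
\int(W_r-W)\,d\nu\lesssim r^\alpha.
\end{equation}
In case (a), the Riesz measure of $W$ has locally bounded mass, and $W_r-W$ is at most its convolution with $C\norm z^{2-4d}\mathbf 1_{\norm z\leq r}$. Every translate of this kernel has $\nu$-integral $O(r^\alpha)$. In case (b), take the means one variable at a time. The same argument applies with the kernel $\log^+(r/\abs{z_j})$, whose integral on any real line is $O(r)$.

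Put $r_k=\exp(-k^{3/2})$. The defect $w$ of a $2^k$-admissible triple is $O(2^k)$. So Proposition \ref{prop:defect} with $s=k^2$ gives, at \emph{every} point of the smaller ball and for large $k$,
$$\abs{w_{r_k}}\leq k^22^{k/2}+Cr_k^{-4d}2^{(6d+1)k}e^{-ck^2}\lesssim k^22^{k/2}.$$
Only $O(2^{2dk})$ multicurves $m$ occur in these triples, and each satisfies $0\leq\chi_m\lesssim2^k$. By \eqref{eq:means}, the series of nonnegative functions $\sum_k\sum_m\big((\chi_m)_{r_k}-\chi_m\big)$ is $\nu$-integrable. Every point where it converges is good. Thus $\nu(E)=0$. \qed

\medskip

We note two consequences. By dominated convergence, $\la\mapsto\chi_\la$ is continuous with values in $L^1_{\rm loc}(\cX)$, so $\la\mapsto T_\la$ is continuous. Also, $\chi_{\phi\la}(\phi\rho)=\chi_\la(\rho)$ for all $\phi$, $\la$ and $\rho$. Indeed this holds for weighted curves, hence almost everywhere for each $\la$, and psh functions which agree almost everywhere are equal.

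\section{Equidistribution in the character variety}\label{sec:equidist}

The upper bound on the potentials of $Z(\gamma_k,t)$ comes from semicontinuity, and it is attained on the Fuchsian locus. We first show that these two facts determine the limit.

\subsection{A rigidity property}

\begin{prop}\label{prop:rigid}
Let $\la\in\ML^1$ and let $\varphi$ be psh on $\cX$. If $\varphi\leq\chi_\la$, with equality at all Fuchsian points, then $\varphi=\chi_\la$.
\end{prop}

\begin{proof}
Write $\la=\la'+\sum_{i=1}^jw_i\alpha_i$, where the $\alpha_i$ are the closed leaves. Fix $0<\eta\leq1$ and a compact set $K$ on which $\chi_{\alpha_i}\geq\eta$ for all $i$. Countably many such sets cover almost all of $\cX$, so it suffices to prove equality almost everywhere on $K$.

For large $h$, Lemma \ref{lem:balanced} applied to $h^2\la$ gives $P=\phi P_0$ with $\norm\phi\lesssim\ell(P)\lesssim h$ and $i(P,\la)\lesssim1/h$. The last bound forces $P$ to contain the $\alpha_i$; we number them first. By Lemma \ref{lem:models}(ii) there is a multitwist $\tau$ such that $\psi=\tau\phi^{-1}$ satisfies $\ell(\psi\la')\lesssim1/h$. We have no control on $\norm\tau$, and we will need none. In the chart of $P_0$, put
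\begin{align*}
W(x)&=\chi_{\psi\la'}(\rho_x)+\frac{C_0}h\log\abs{Q(x)},\\
V(x)&=\varphi(\psi^{-1}\rho_x)-\sum_{i\leq j}w_i\log\abs{u_i}+\frac{C_0}h\log\abs{Q(x)}.
\end{align*}
By \eqref{eq:growth}, for a suitable constant $C_0$, the function $W$ extends to a psh function on $\cc^{2d}$ of degree $O(1/h)$. On the region where $\abs{u_i}>1$ for $i\leq j$, we have
$$W(x)-V(x)=(\chi_\la-\varphi)(\psi^{-1}\rho_x)\geq0.$$
So $V$ extends across $\set{Q=0}$ as a psh function on this region.

Let $y\in\cC$ satisfy $y_i\geq\eta$ for $i\leq j$, and let $\Omega$ be the product of $2d$ annuli $\set{e^{-\eta}<\abs z<e^\eta}$. On the dilate $e^y\Omega$ we have $V\leq W\leq W^\sharp(y)+C/h$. By Lemma \ref{lem:remez}(ii), there is $y'\in y+[0,\eta/2]^{2d}$ with $Q(e^{y'})\neq0$ and $W(e^{y'})\geq W^\sharp(y)-C/h$. The point $e^{y'}$ is Fuchsian, so $V=W$ there. Therefore \eqref{eq:dns} applies to $z\mapsto h\,(V(e^yz)-W^\sharp(y))$ on $\Omega$, uniformly in $h$ and $y$. We conclude that
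$$\set{x\in\TT_y,\ (\chi_\la-\varphi)(\psi^{-1}\rho_x)>s/h}\quad\text{has measure at most }Ce^{-cs}.$$

By Lemma \ref{lem:chart}(iv), $\tau$ permutes these tori and preserves their Haar measures. Hence the same estimate holds with $\phi$ in place of $\psi^{-1}$. Take $s=\sqrt h$. Since $\phi^{-1}K\subset\cX(Ch)$, Lemma \ref{lem:volume} yields
$$\vol\big\{\rho\in K,\ \chi_\la(\rho)-\varphi(\rho)>h^{-1/2}\big\}\leq Ch^{2d}e^{-c\sqrt h}.$$
It remains to let $h\to\infty$.
\end{proof}

\subsection{Proofs of Theorems \ref{theo:equidist} and \ref{theo:random}}

\begin{proof}[Proof of Theorem \ref{theo:equidist}]
Let $\varphi_k(\rho)=\frac1{2\ell(\gamma_k)}\log\abs{\tr^2\rho(\gamma_k)-t}$. By \eqref{eq:trace}, we have $\varphi_k\leq\chi_{\gamma_k}/\ell(\gamma_k)+o(1)$, with equality at each Fuchsian point. By \S\ref{subs:def}, the $\varphi_k$ are locally uniformly bounded above, $\limsup\varphi_k\leq\chi_\la$, and $\varphi_k\to\chi_\la$ at Fuchsian points.

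We now use the compactness theorem for subharmonic functions \cite[Thms 3.2.12 and 3.2.13]{Ho}. Every subsequence has a further subsequence converging in $L^1_{\rm loc}$ to a psh function $\varphi$. Along it, $\varphi\geq\limsup\varphi_k$ everywhere, with equality almost everywhere. So $\varphi$ satisfies the assumptions of Proposition \ref{prop:rigid}. Hence $\varphi_k\to\chi_\la$ in $L^1_{\rm loc}$, and we apply $dd^c$.

Continuity of $T_\la$ was proved above. For injectivity, suppose that $H=\chi_\la-\chi_{\la'}$ is pluriharmonic. Let $a$ be any curve, and take a chart with $a_1=a$. Fix Fuchsian values of all the coordinates except $z=v_1\in\cc^*$. By \eqref{eq:growth}, $\abs H\lesssim1+\abs{\log\abs z}$, so $H=\beta\log\abs z+\beta'$ for some constants $\beta,\beta'$. For $z>0$ we are twisting a hyperbolic surface by $\pm2\log z$ about $a$. Hence $\chi_\la/\abs{\log z}\to i(a,\la)$, both as $z\to\infty$ and as $z\to0$, and likewise for $\la'$. Therefore $\beta=i(a,\la)-i(a,\la')=-\beta$. Since $a$ is arbitrary, $\la=\la'$.
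\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:random}]
By Theorem \ref{theo:equidist} and the compactness of $\ML^1$, the difference $\frac1{2\ell(\gamma)}[Z(\gamma,t)]-T_{\gamma/\ell(\gamma)}$ tends to $0$ as the length of the curve $\gamma$ tends to infinity. By Mirzakhani's theorem \cite{Mir}, the law of $\gamma/\ell(\gamma)$ converges to $m_X$. The two convergence statements follow.

If $\Theta$ is a positive test form, the function $\la\mapsto\langle T_\la,\Theta\rangle$ is continuous and nonnegative. Since $m_X$ has full support, its integral vanishes if and only if it vanishes on all curves. So the support of $\tsimp$ is the closure of the union of the supports of the $T_\gamma$. Finally, $\chi_\gamma$ is the Green function of $[-2,2]$ composed with the nonconstant holomorphic function $\tr\rho(\gamma)$. Hence the support of $T_\gamma$ is $\set{\tr\rho(\gamma)\in[-2,2]}$.
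\end{proof}

\subsection{General divisors}
We work in the chart of one model. For a nonzero polynomial $f=\sum c_\alpha x^\alpha$, put $\deg_yf=\max_{c_\alpha\neq0}\langle\alpha,y\rangle$. Then $(\log\abs f)^\sharp(y)=\deg_yf+O(1)$. This degree extends additively to rational functions. The degree of a sum whose terms have distinct degrees is the largest of them.

We need to rule out cancellation between different multicurves. For closed surfaces, the next lemma is contained in the work of March\'e and Simon \cite{MS}.

\begin{lem}\label{lem:distinct}
If two multicurves satisfy $i(m,\cdot)=i(m',\cdot)$ on a nonempty open set $U\subset\ML$, then $m=m'$.
\end{lem}

\begin{proof}
Since weighted curves are dense, $U$ contains a point $\sum w_i\alpha_i$, where $(\alpha_i)$ is a pants decomposition and all $w_i>0$. Use the corresponding Dehn--Thurston coordinates. By varying the weights, we see that $m$ and $m'$ have the same coordinates $p_i$.

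Fix $i$. Let $\beta$ be dual to $\alpha_i$, and let $\tau$ be the twist about $\alpha_i$. For large $k$, we can replace $w_i\alpha_i$ by a multiple of $\tau^k\beta$ without leaving $U$. Hence $i(\beta,\tau^{-k}m)=i(\beta,\tau^{-k}m')$.

Once the $p_j$ are fixed, $i(\beta,\cdot)$ does not depend on $\theta_j$ for $j\neq i$. This is clear if $p_j=0$. Otherwise, it is periodic in $\theta_j$ and has finitely many affine pieces. As a function of $\theta_i$, it is piecewise affine and proper, so it is strictly monotone near $\pm\infty$. If $p_i>0$, taking $k$ large gives $\theta_i(m)=\theta_i(m')$. If $p_i=0$, it increases strictly with the weight of $\alpha_i$, and the conclusion is the same.
\end{proof}

\begin{lem}\label{lem:max}
If $f=\sum_{m\in\Sigma}c_m\tr_m$ with $c_m\neq0$, then $\deg_yf=\max_{m\in\Sigma}\deg_y\tr_m$ for all $y\in\cC$. Moreover $\deg_y\tr_m\geq0$.
\end{lem}

\begin{proof}
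Choose $x^0\in(1,2)^{2d}$ with algebraically independent coordinates over $\qq$. For $y\in\cC$, put $x(s)=(x^0_je^{sy_j})_j$. Every nonzero $f_0\in\qq(x)$ satisfies $s^{-1}\log\abs{f_0(x(s))}\to\deg_yf_0$ as $s\to\infty$. In particular $\rho_{x(s)}$ is defined and Fuchsian for large $s$, and $s^{-1}\chi_\gamma(\rho_{x(s)})\to\deg_y\tr_\gamma$ for every curve $\gamma$. By Thurston's compactification theorem, there is $\mu_y\in\ML$ with
$$\deg_y\tr_m=i(\mu_y,m)\quad\text{for every multicurve }m.$$

The map $y\mapsto\mu_y$ is continuous. Let us check that it is injective. We have $y_i=i(\mu_y,a_i)$ for $i\leq d$. Twisting $b_i$ about $a_i$ has the effect of adding an arbitrary multiple of $y_i$ to $y_{d+i}$ in $\deg_y\tr_{b_i}$. This degree depends only on $y_1,\dots,y_d$ and $y_{d+i}$, and it is strictly increasing for large $y_{d+i}$, by the proof of Lemma \ref{lem:volume}. So $\mu_y$ determines $y_{d+i}$ as well.

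By invariance of domain, $y\mapsto\mu_y$ is open. By Lemma \ref{lem:distinct}, the numbers $\deg_y\tr_m$, $m\in\Sigma$, are therefore distinct for a dense set of $y\in\cC$. The formula holds for those $y$, and then for all $y\in\cC$ by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:hyp}]
For $\rho\in K$, put $\rho'=\phi^{-1}\rho$, and let $x,y$ be its coordinates. Apply Lemma \ref{lem:remez}(i) to the numerators and denominators of $f$ and of the traces of the finitely many curves occurring in $\Sigma$. Then use \eqref{eq:trace}, \eqref{eq:size} and Lemma \ref{lem:volume}. For $s\geq1$, outside a subset of $K$ of volume $C\norm\phi^{2d}e^{-cs}$, we obtain
$$\log\abs{f(\rho')}=\deg_yf+O(s),\qquad\chi_m(\rho')=\deg_y\tr_m+O(s)\quad(m\in\Sigma).$$
By Lemma \ref{lem:max}, $\log\abs{f(\phi^{-1}\rho)}=\max_m\chi_{\phi m}(\rho)+O(s)$ there. Integrating the tail bound $C\min(1,\norm\phi^{2d}e^{-cs})$ in $s$ gives the $L^1$ estimate.

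If $\phi$ is pseudo-Anosov, then $\log\norm{\phi^k}=O(k)$ and $\Lambda^{-k}\phi^km\to i(m,\la^-)\la^+$ (see \cite[Expos\'e 12]{FLP}). The second assertion follows from the continuity of $\la\mapsto\chi_\la$ in $L^1_{\rm loc}$.
\end{proof}

\section{Further remarks, open problems}\label{sec:further}

\subsection{}\label{subs:sharp}
The exceptional set in Theorem \ref{theo:length} cannot have smaller dimension. Let $S$ be closed, and let $a,b$ be the first pair of standard generators. Suppose that $\rho(a)=\mathrm{diag}(u,u^{-1})$ with $\abs u>1$, and that the upper left entry of $\rho(b)$ vanishes. This defines a piece of complex hypersurface. It is nonempty, since we can send the second pair of generators to $(\rho(b),\rho(a))$ and the others to the identity. On it, the simple curves $a^kb$ have bounded traces, although $\frac1k(a^kb)\to a$ in $\ML$ and $\chi_a(\rho)>0$. So $\la\mapsto\chi_\la(\rho)$ is discontinuous. This is also why we work on all of $\cX$, rather than in an arbitrary holomorphic family as in \cite{DD2}.

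\subsection{}\label{subs:shimizu}
Theorem \ref{theo:equidist} does not extend to all sequences of closed geodesics. On the once-punctured torus, let $p=[a,b]$, and consider Shimizu's sequence $g_0=apa^{-1}$, $g_{k+1}=g_kpg_k^{-1}$. The geodesics $\gamma_k=pg_k$ have length $\asymp2^k$. A matrix computation gives $\tr\rho(\gamma_k)=2-w^{2^k}$, where $w=2-\tr\rho(\gamma_0)$. The function $w$ vanishes when $\tr\rho(a)=0$, because $\rho(a)$ then conjugates $\rho(p)$ to its inverse. The limit of $2^{-k}[Z(\gamma_k,t)]$ is $2dd^c\log^+\abs w$ for $t\neq4$, whereas for $t=4$ it is $dd^c\log^+\abs w+[w=0]$. We do not know whether this can happen on a closed surface.

\subsection{}
By Theorem \ref{theo:random}, for each $t\in[0,4]$ and each topological type of simple curve, the closure of the union of the corresponding $Z(\gamma,t)$ is the support of $\tsimp$. So it depends neither on $t$ nor on the type. A question of McMullen, recorded in \cite{Du}, asks whether simple curves suffice to approximate every bifurcation. On $\cX$, it amounts to asking whether this support is the whole bifurcation locus. We do not settle it.

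\subsection{}
Our results descend to the component of the $\mathrm{PSL}(2,\cc)$ character variety which contains Teichm\"uller space. The proofs need Fuchsian points in the charts, so they do not cover representations of closed surface groups which fail to lift to $\SL$. It would be interesting to treat these, and also groups of higher rank, where Hitchin representations are natural candidates for the shadows.

\end{document}
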